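\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}

\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\tr}{tr}
\newcommand\R{{\mathbf R}}
\newcommand\Z{{\mathbf Z}}
\newcommand\Q{{\mathbf Q}}
\newcommand\C{{\mathbf C}}
\newcommand\inv{{-1}}
\newcommand\from\colon
\newcommand\abs[1]{\left| #1 \right|}
\newcommand\norm[1]{\left\| #1 \right\|}

\title{Sharp bounds for the asymmetry of parageometric\\ and other outer automorphisms of free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Handel and Mosher proved that the expansion factors of a parageometric outer automorphism $\phi$ of $F_r$ satisfy $\lambda(\phi)>\lambda(\phi^\inv)$. We determine how far apart these numbers can be. For parageometric $\phi$ with $\lambda(\phi)$ of algebraic degree $D\ge3$, the ratios $\log\lambda(\phi)/\log\lambda(\phi^\inv)$ form a dense subset of $[1,D-1]$. For arbitrary $\phi\in\Out(F_r)$ we prove that $\lambda(\phi)\le\lambda(\phi^\inv)^{2r-2}$, and when $r\ge3$ the ratios of fully irreducible elements form a dense subset of $[\frac1{2r-2},2r-2]$. The proof uses a weighted count of spanning subgraphs which does not increase under Stallings folds. It also shows that for $r\ge3$ the optimal exponent bounding the length of an inverse is $2r-2$ in $\Out(F_r)$ and $2r-1$ in $\Aut(F_r)$, answering two questions of Ladra, Silva and Ventura.
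\end{abstract}

\section{Introduction}

The group $\Out(F_r)$ is often studied by comparison with mapping class groups and with $\GL_r(\Z)$. These two models disagree about the effect of inversion on growth. A pseudo-Anosov mapping class and its inverse stretch curves at the same rate. The spectral radius of a matrix in $\GL_r(\Z)$, on the other hand, is bounded only by the $(r-1)$st power of the spectral radius of its inverse. We shall see that for $r\ge3$ the group $\Out(F_r)$ follows neither model: its exponent is $2r-2$.

\paragraph{Expansion factors.} Fix a basis $x_1,\ldots,x_r$ of $F_r$, $r\ge2$. Write $\abs w$ for word length and $\norm w$ for cyclically reduced length. The \emph{expansion factor} of $\phi\in\Out(F_r)$ is
$$\lambda(\phi)=\sup_{w\ne1}\ \limsup_{n\to\infty}\norm{\phi^n(w)}^{1/n}.$$
Suppose that $\phi$ is \emph{fully irreducible}, that is, no positive power of $\phi$ fixes the conjugacy class of a nontrivial proper free factor. Then $\lambda(\phi^{\pm1})>1$, and we measure the asymmetry of $\phi$ by
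$$\delta(\phi)=\frac{\log\lambda(\phi)}{\log\lambda(\phi^\inv)}.$$
Handel and Mosher \cite{HM:ratio} proved that the supremum $C_r$ of $\delta$ in rank $r$ is finite, and Algom-Kfir and Bestvina \cite{AB} gave a second proof. Neither argument identifies $C_r$. Dowdall, Kapovich and Leininger \cite{DKL} showed that $C_r$ is unbounded as a function of $r$. See \cite{Coulbois} for an interpretation of $\delta$ in terms of Hausdorff dimension.

\paragraph{Parageometric outer automorphisms.} An outer automorphism is \emph{geometric} if it is induced by a homeomorphism of a compact surface. An $\R$-tree with an action of $F_r$ is \emph{geometric} if it is dual to a measured foliation on a finite $2$-complex \cite{LP}. A fully irreducible $\phi$ is \emph{parageometric} when its attracting tree is geometric although $\phi$ is not. The main theorem of \cite{HM:para} is that $\delta(\phi)>1$ in this case; see also \cite{BBC,CH}. We complete that inequality as follows.

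\begin{theorem}\label{ThmPara}
If $\phi\in\Out(F_r)$ is parageometric and the algebraic number $\lambda(\phi)$ has degree $D$, then
$$\lambda(\phi^\inv)<\lambda(\phi)\le\lambda(\phi^\inv)^{\min\{D-1,\;2r-2\}}.$$
\end{theorem}

The first inequality is quoted from \cite{HM:para}, and the second is proved here. Our next result shows that the first cannot be improved by any constant factor, and that the exponent $D-1$ cannot be lowered.

\begin{theorem}\label{ThmParaSharp}
Let $r\ge3$.
\begin{enumerate}
\item The numbers $\delta(\phi)$, for parageometric $\phi\in\Out(F_r)$ with $\lambda(\phi)$ of degree $r$, form a dense subset of $[1,r-1]$.
\item The infimum of $\lambda(\phi)/\lambda(\phi^\inv)$ over parageometric $\phi\in\Out(F_r)$ is $1$.
\end{enumerate}
\end{theorem}

Thus, if the degree $D\ge3$ is fixed and the rank is free, the closure of the set of parageometric ratios is exactly $[1,D-1]$. The bound $2r-2$ needs no hypothesis on $\phi$, and it is the exact value of $C_r$.

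\begin{theorem}\label{ThmAll}
Every $\phi\in\Out(F_r)$ satisfies $\lambda(\phi)\le\lambda(\phi^\inv)^{2r-2}$. If $r\ge3$ then the numbers $\delta(\phi)$, for fully irreducible $\phi\in\Out(F_r)$, form a dense subset of $[\frac1{2r-2},\,2r-2]$. In particular $C_r=2r-2$.
\end{theorem}

Behind this theorem is an inequality that involves no iteration. For $\Phi\in\Aut(F_r)$ and $\phi\in\Out(F_r)$ put
$$\abs\Phi=\frac1r\sum_{i=1}^r\abs{\Phi(x_i)},\qquad \abs\phi=\min_{\Phi\in\phi}\abs\Phi.$$

\begin{theorem}\label{ThmLength}
All $\Phi\in\Aut(F_r)$ and $\phi\in\Out(F_r)$ satisfy
$$\abs{\Phi^\inv}\le\abs\Phi^{2r-1}\qquad\text{and}\qquad\abs{\phi^\inv}\le4r^2\abs\phi^{2r-2}.$$
For $r\ge3$ both bounds have the optimal order: the maximum of $\abs{\Phi^\inv}$ over $\abs\Phi\le n$ is comparable to $n^{2r-1}$, and the maximum of $\abs{\phi^\inv}$ over $\abs\phi\le n$ is comparable to $n^{2r-2}$, with constants depending only on $r$.
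\end{theorem}

These two maxima were introduced by Ladra, Silva and Ventura \cite{LSV}. They found the orders $n^2$ and $n$ in rank~$2$. In higher rank they proved lower bounds of orders $n^r$ and $n^{r-1}$, and deduced from \cite{AB} a polynomial upper bound of unspecified degree for $\Out(F_r)$. They asked for the exact orders, and whether any polynomial bound holds for $\Aut(F_r)$. Theorem~\ref{ThmLength} answers both questions.

It also gives the best multiplicative constant in the quasi-symmetry theorem of \cite{AB}. For marked graphs $X,Y$ of volume one, the Lipschitz distance $d_L(X,Y)$ is the logarithm of the largest ratio of the length of a conjugacy class in $Y$ to its length in $X$.

\begin{corollary}
For each $\epsilon>0$ there is a constant $B=B(r,\epsilon)$ such that
$$d_L(Y,X)\le(2r-2)\,d_L(X,Y)+B$$
whenever $X$ and $Y$ have no essential loop shorter than $\epsilon$. If $r\ge3$ and $\epsilon\le1/r$, then $2r-2$ cannot be replaced by a smaller number.
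\end{corollary}

\begin{proof}
By cocompactness it suffices to consider the orbit of the rose $X_0$ with petals of length $1/r$. By Fact~\ref{FactSize} below, $d_L(X_0,X_0\phi)-\log\abs\phi$ is bounded. Now apply Theorem~\ref{ThmLength}.
\end{proof}

\paragraph{Sketch of the proofs.} Factor an automorphism into Stallings folds. The idea of controlling asymmetry by a function of the intermediate graphs comes from \cite{AB}, but our function is different. We mark a set of vertices, called pins, which meets every cycle, and we identify the pins to one point. We then count the connected spanning subgraphs with exactly one cycle, weighting each by the length of its cycle pulled back to the initial graph. This is a relative of Kirchhoff's spanning tree polynomial. In Section~\ref{SectionPins} we show that the triangle inequality prevents the count from increasing under a fold.

For this to be useful, a small set of pins must meet every cycle at every stage. We find $r$ such pins by choosing them in the last graph and lifting them backward. The count for the initial rose is then a polynomial of degree $2r-2$ in the lengths of its $2r$ half-petals, while the count for the final rose dominates the length of the inverse.

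Section~\ref{SectionUpper} derives the upper bounds, including the bound $D-1$, which comes from a separate arithmetic property of geometric trees. Sections~\ref{SectionSharp} and~\ref{SectionParaExamples} construct the examples.

\paragraph{What is the parageometric supremum in a fixed rank?} We do not settle this question. Theorems~\ref{ThmPara} and~\ref{ThmParaSharp} place the supremum of $\delta$ over the parageometric elements of $\Out(F_r)$ between $r-1$ and $2r-2$. The examples of Section~\ref{SectionSharp} approach $2r-2$, but we do not claim that they are parageometric. By Theorem~\ref{ThmPara}, a parageometric example with $\delta>r-1$ must have an expansion factor of degree greater than $r$.

\section{Preliminaries}

\subsection{Lengths and homology}

\begin{fact}\label{FactSize}
For $\phi\in\Out(F_r)$ and $w\in F_r$ we have
$$\norm{\phi(w)}\le r\abs\phi\norm w\qquad\text{and}\qquad\abs\phi\le1+\max_{\abs v\le2}\norm{\phi(v)}.$$
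Consequently $\lambda(\phi)=\limsup_n\abs{\phi^n}^{1/n}$ and $\lambda(\phi)\le r\abs\phi$.
\end{fact}

\begin{proof}
The first inequality is clear. For the second, let $N$ be the maximum, choose $\Phi\in\phi$, and let $g_i=\Phi(x_i)$ act on the Cayley tree. The points moved at most $N$ by $g_i$ form the closed $\frac12(N-\norm{g_i})$-neighborhood of its axis. If the axes of $g_i$ and $g_j$ are at distance $s>0$, then $\norm{g_i}+\norm{g_j}+2s=\norm{g_ig_j}\le N$. So these neighborhoods are subtrees which meet pairwise, and they have a common point. A nearest vertex is moved at most $N+1$ by every $g_i$, and conjugating $\Phi$ by that vertex gives the inequality. The consequences follow at once.
\end{proof}

Let $M_\phi\in\GL_r(\Z)$ be the action of $\phi$ on homology, and let $\rho$ denote spectral radius. Abelianization does not increase length, so
\begin{equation}\label{EqTrace}
\lambda(\phi)\ge\rho(M_\phi)\ge\abs{\tr M_\phi}/r.
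\end{equation}
We say that $\phi$ is \emph{Pisot} if exactly one eigenvalue of $M_\phi$, counted with multiplicity, has modulus at least $1$.

\begin{fact}\label{FactHomology}\quad
\begin{enumerate}
\item Suppose that $M_\phi$ has irreducible characteristic polynomial, and an eigenvalue larger in modulus than all the others. Then the same holds for each positive power of $M_\phi$, and $\phi$ is fully irreducible.
\item If $r\ge3$ and $\phi$ is Pisot, then $M_\phi$ has irreducible characteristic polynomial, and $\phi$ is fully irreducible and not geometric.
\end{enumerate}
\end{fact}

\begin{proof}
(1) Let $\xi$ be the dominant eigenvalue. The characteristic polynomial of $M_\phi^n$ is a power of the minimal polynomial of $\xi^n$, and has $\xi^n$ as a simple root, so it is irreducible. A nontrivial proper free factor whose conjugacy class is fixed by $\phi^n$ would give a nontrivial proper rational subspace invariant under $M_\phi^n$.

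(2) Every nonconstant monic integral factor of the characteristic polynomial has constant term $\pm1$, and hence a root of modulus at least $1$. So the polynomial is irreducible and (1) applies. Suppose that $\phi$ is induced by a homeomorphism of a surface. No eigenvalue is a root of unity, so every boundary component is rationally null-homologous. The surface is therefore orientable with connected boundary. Its intersection form is nondegenerate and is preserved by $M_\phi^2$, so the spectrum of $M_\phi^2$ is invariant under inversion. This contradicts the Pisot condition when $r\ge3$.
\end{proof}

\subsection{Attracting trees}\label{SectionTrees}

Let $\phi$ be fully irreducible, with attracting tree $T$. Translation length in $T$ satisfies $\ell_T(\phi(w))=\lambda(\phi)\ell_T(w)$. We use the following known results.

\begin{itemize}
\item[(T1)] If $T$ is geometric, then it is obtained by gluing translates of a finite subtree $K$ along the edges of the Cayley tree \cite[Sections I and II]{GL}, \cite{LP}. In particular $K\cap x_iK\ne\emptyset$ for all $i$, and $uK\cap vK\subset wK$ whenever $w$ lies between $u$ and $v$ in the Cayley tree.
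\item[(T2)] If $T$ is not geometric, then it is a strong limit of proper simplicial $F_r$-trees \cite[Sections 3.1--3.3]{HM:para}. Thus, given $o\in T$ and a finite set $\Sigma\subset F_r$, there are a proper simplicial $F_r$-tree $S$, an equivariant $1$-Lipschitz map $S\to T$, and a preimage of $o$, also written $o$, such that $d_S(o,wo)=d_T(o,wo)$ for all $w\in\Sigma$.
\item[(T3)] If $\phi$ is not geometric then $F_r$ acts freely on $T$. In that case the sum of $(\text{valence}-2)$ over the orbits of branch points is at most $2r-2$, with equality if and only if $T$ is geometric \cite{GL}, \cite[Section 4]{CH}.
\end{itemize}

\paragraph{Positive automorphisms.} Suppose also that $\phi$ has a representative $\Phi$ taking each $x_i$ to a positive word. Then $\Phi$ defines a train track map $f$ of the rose, with transition matrix $M_\phi$, and $\lambda=\lambda(\phi)$ equals $\rho(M_\phi)$ \cite{BH}. There is a homomorphism $t\from F_r\to\R$ with all $t(x_i)>0$ and $t\circ\Phi=\lambda t$. Give the edges of the Cayley tree the lengths $t(x_i)$. Then $T$ is the metric quotient of the Cayley tree for the pseudometric $\lim_n\lambda^{-n}d(\tilde f^np,\tilde f^nq)$; see \cite{GJLL} or \cite[Section 2.2]{CH}. We call the image $o\in T$ of the identity the \emph{base point of $\Phi$}. By construction,
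\begin{equation}\label{EqPositive}
d_T(o,wo)=t(w)\quad\text{whenever some $\Phi^n(w)$ is a positive word.}
\end{equation}

\section{Pinned graphs}\label{SectionPins}

\subsection{A weighted count of subgraphs}

A \emph{cycle} in a graph is an embedded circle. A \emph{pinned graph} is a finite connected graph $\Gamma$ together with a nonempty set $P$ of vertices, the \emph{pins}, such that every cycle contains a pin. A \emph{weight} on $(\Gamma,P)$ is a function $\omega\ge0$ on paths with endpoints in $P$, depending only on the homotopy class rel endpoints, such that
$$\omega(\bar\sigma)=\omega(\sigma)\qquad\text{and}\qquad\omega(\sigma\tau)\le\omega(\sigma)+\omega(\tau).$$
A homotopy equivalence of pinned graphs which restricts to a bijection of pins induces a bijection of these homotopy classes. We use it to transport weights in either direction.

Let $\Gamma/P$ be the graph obtained by identifying all the pins to one vertex $*$. Every cycle of $\Gamma/P$ passes through $*$. It therefore comes from a path in $\Gamma$ with endpoints in $P$, unique up to reversal, and so it has a weight. A \emph{unicycle} is a connected subgraph $U\subset\Gamma/P$ which contains every vertex and has first Betti number $1$. Write $\omega(U)$ for the weight of its unique cycle. With one variable $\ell_e$ for each edge, define
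$$W_\Gamma(\ell)=\sum_U\omega(U)\prod_{e\notin U}\ell_e,\qquad W(\Gamma)=W_\Gamma(1,\ldots,1)=\sum_U\omega(U).$$

\begin{fact}\label{FactCollapse}
If an edge $e$ has distinct endpoints in $\Gamma/P$, then setting $\ell_e=0$ in $W_\Gamma$ gives $W_{\Gamma/e}$.
\end{fact}

\begin{proof}
Collapsing $e$ is a homotopy equivalence which is injective on $P$, and the image of $P$ meets every cycle of $\Gamma/e$. The terms which survive are those with $e\subset U$. The map $U\mapsto U/e$ is a bijection from these unicycles to the unicycles for $\Gamma/e$, and it takes the cycle of $U$ to the cycle of $U/e$.
\end{proof}

\begin{lemma}\label{LemmaKey}
Let $o\notin P$ be a vertex of valence three, incident to distinct edges $e_1,e_2,e_3$, and write $\partial_i=\partial/\partial\ell_{e_i}$. Then $(\partial_1+\partial_2-\partial_3)W_\Gamma$ has nonnegative coefficients.
\end{lemma}

\begin{proof}
The terms of $\partial_iW_\Gamma$ come from the unicycles $U$ which omit $e_i$. Group them according to the subgraph $B=U\cup e_i$, which is connected, contains every vertex, and has first Betti number $2$. The coefficient of $\prod_{e\notin B}\ell_e$ in $(\partial_1+\partial_2-\partial_3)W_\Gamma$ is then $\omega_1+\omega_2-\omega_3$, where
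$$\omega_i=\begin{cases}\omega(B-e_i)&\text{if $e_i$ lies on a cycle of $B$,}\\0&\text{otherwise.}\end{cases}$$
We may assume that $e_3$ lies on a cycle of $B$. Then so does at least one of $e_1,e_2$.

\subparagraph{Case 1: only one of them does, say $e_1$.} A cycle of $B$ then contains $e_1$ if and only if it contains $e_3$. So $B-e_1$ and $B-e_3$ have the same cycle, and $\omega_1=\omega_3$.

\subparagraph{Case 2: both do.} The union of the cycles of $B$ is a pair of disjoint circles, a figure eight, or a theta graph. Since $o$ has valence three in this union, it is a theta graph. It consists of paths $\tau_1,\tau_2,\tau_3$ from $o$ to a second vertex $o'$, where $\tau_i$ begins with $e_i$. Its three cycles all contain $*$, and their only common points are $o$ and $o'$. Hence $o'=*$, and each $\tau_i$ comes from a path in $\Gamma$ from $o$ to a pin. Therefore
$$\omega_3=\omega(\bar\tau_1\tau_2)\le\omega(\bar\tau_1\tau_3)+\omega(\bar\tau_3\tau_2)=\omega_2+\omega_1,$$
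as required.
\end{proof}

\subsection{Folds}

By a \emph{fold} $f\from\Gamma\to\Gamma'$ we mean the quotient map identifying an edge from $v$ to $v_1$ with an edge from $v$ to $v_2$, where the vertices $v,v_1,v_2$ are distinct. It is a homotopy equivalence.

\begin{proposition}\label{PropFold}
Let $f\from(\Gamma,P)\to(\Gamma',P')$ be a fold of pinned graphs which takes $P$ bijectively to $P'$. For weights corresponding under $f$, we have $W(\Gamma')\le W(\Gamma)$.
\end{proposition}

\begin{proof}
Form a graph $\Gamma^*$ from $\Gamma$ by deleting the two folded edges, adding a vertex $o$, and joining $o$ to $v_1,v_2,v$ by edges $e_1,e_2,e_3$ respectively. Collapsing $e_3$ gives $\Gamma$, and collapsing $e_1\cup e_2$ gives $\Gamma'$. The second collapse is homotopic rel $P$ to the first followed by $f$.

We check that $(\Gamma^*,P)$ is pinned. A cycle which misses $P$, and which either avoids $o$ or contains $e_3$, collapses to a cycle of $\Gamma$ missing $P$. Any other cycle missing $P$ contains $e_1\cup e_2$, and collapses to a cycle of $\Gamma'$ missing $P'$. Both are impossible.

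Transport the weight to $\Gamma^*$. For $0\le s\le1$, evaluate $W_{\Gamma^*}$ at $\ell_{e_1}=\ell_{e_2}=1-s$ and $\ell_{e_3}=s$, with all other variables equal to $1$. By Lemma~\ref{LemmaKey} the result is a nonincreasing function of $s$. By Fact~\ref{FactCollapse} its value at $s=0$ is $W(\Gamma)$. The vertices $v_1,v_2$ are distinct and are not both pins, so Fact~\ref{FactCollapse} applies to $e_1$ and then to $e_2$, and the value at $s=1$ is $W(\Gamma')$.
\end{proof}

\subsection{Choosing the pins}

A fold can create a cycle which misses the image of $P$. For this reason we choose pins by working backward.

Let $\Gamma$ be connected of rank $r$. An oriented edge $E$ determines a class $[E]\in H^1(\Gamma;\Q)$, which counts signed crossings of $E$. A \emph{cut system} is a tuple of oriented edges $(E_1,\ldots,E_r)$ whose classes form a basis. Every cycle crosses some $E_i$, so the initial vertices of a cut system meet every cycle. Such collections of points are the break divisors of tropical geometry \cite{MZ,ABKS}.

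\begin{fact}\label{FactLift}
If $f\from\Gamma\to\Gamma'$ is a fold and $(E_i')$ is a cut system of $\Gamma'$, then $\Gamma$ has a cut system $(E_i)$ with $f(E_i)=E_i'$.
\end{fact}

\begin{proof}
The class $f^*[E_i']$ is the sum of $[E]$ over the oriented edges $E$ mapping to $E_i'$. Expand the nonzero product $f^*[E_1']\wedge\cdots\wedge f^*[E_r']$, and choose a nonzero term.
\end{proof}

\section{Proof of Theorem \ref{ThmPara}}\label{SectionUpper}

\subsection{The bound in terms of rank}

We first prove the inequalities of Theorems~\ref{ThmLength} and~\ref{ThmAll}. Let $\Phi\in\Aut(F_r)$, with outer class $\phi$. Let $R$ be the standard rose with each petal subdivided into two edges. Let $\Gamma_0$ be a rose whose $i$th petal is subdivided into $2\abs{\Phi(x_i)}$ edges. Spelling the words $\Phi(x_i)$ gives a map $\Gamma_0\to R$ which takes edges to edges and center to center, and which induces $\Phi$. By \cite{Stallings} it factors as a sequence of folds
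$$\Gamma_0\to\Gamma_1\to\cdots\to\Gamma_m=R.$$
These are folds in our sense. Indeed, no $\Gamma_j$ has an edge which is a loop, because $R$ has none, and no fold lowers the rank, because $\Phi$ is injective.

In $R$, let $E_i$ be an oriented edge starting at the midpoint of the $i$th petal. These edges form a cut system. Use Fact~\ref{FactLift} to lift it successively to $\Gamma_{m-1},\ldots,\Gamma_0$, and let $P_j\subset\Gamma_j$ be the set of initial vertices of the lifted system. The $r$ initial vertices map to distinct midpoints of $R$. So each $(\Gamma_j,P_j)$ is a pinned graph, and each fold is a bijection on pins.

In $\Gamma_0$ the cut system has one edge on each petal, and the center is not a pin. The pins therefore divide the petals into $2r$ \emph{half-petals}. Let $n_1,\ldots,n_{2r}$ be their numbers of edges. The mean of these numbers is $\abs\Phi$, so by Maclaurin's inequality their elementary symmetric functions $\mathsf e_k$ satisfy
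\begin{equation}\label{EqMaclaurin}
\mathsf e_k\le\binom{2r}{k}\abs\Phi^k.
\end{equation}
Define $\omega(\sigma)$ to be the number of half-petals, with multiplicity, crossed by the reduced path homotopic to $\sigma$. This is a weight, and we transport it along the sequence.

\paragraph{Outer automorphisms.} A unicycle in $\Gamma_0/P_0$ contains two entire half-petals and omits exactly one edge from each of the others. Its weight is $2$. By Proposition~\ref{PropFold} and \eqref{EqMaclaurin},
$$W(R)\le W(\Gamma_0)=2\,\mathsf e_{2r-2}\le2\binom{2r}2\abs\Phi^{2r-2}.$$
The unicycles of $R/P_m$ are the pairs of edges. So every reduced two-edge path in $R$ from a midpoint to a midpoint has weight at most $W(R)$. A nontrivial $w\in F_r$ is represented up to conjugacy by a concatenation of $\norm w$ such paths. The corresponding loop in $\Gamma_0$ represents $\phi^\inv(w)$, so its weight is at least $2\norm{\phi^\inv(w)}$. Hence
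$$\norm{\phi^\inv(w)}\le\binom{2r}2\abs\Phi^{2r-2}\norm w.$$
Choose $\Phi$ with $\abs\Phi=\abs\phi$. Fact~\ref{FactSize} gives
$$\abs{\phi^\inv}\le1+2r(2r-1)\abs\phi^{2r-2}\le4r^2\abs\phi^{2r-2}.$$
Apply this to $\phi^{-n}$, take $n$th roots, and use Fact~\ref{FactSize} again, to obtain
\begin{equation}\label{EqRank}
\lambda(\phi)\le\lambda(\phi^\inv)^{2r-2}\qquad\text{for all }\phi\in\Out(F_r).
\end{equation}

\paragraph{Automorphisms.} Add to each $P_j$ the image of the center of $\Gamma_0$. This point maps to the center of $R$, so the folds are still bijections on pins. A unicycle for $\Gamma_0$ now contains one entire half-petal, omits one edge from each of the others, and has weight $1$. So
$$W(\Gamma_0)=\mathsf e_{2r-1}\le2r\abs\Phi^{2r-1}.$$
The unicycles for $R$ are the single edges. The $i$th petal of $R$ has weight $2\abs{\Phi^\inv(x_i)}$, which is at most the sum of the weights of its two edges. Thus $W(R)\ge2r\abs{\Phi^\inv}$, and Proposition~\ref{PropFold} gives $\abs{\Phi^\inv}\le\abs\Phi^{2r-1}$.

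\subsection{The bound in terms of degree}

The next proposition extends to geometric trees Fried's observation \cite{Fried} that pseudo-Anosov expansion factors are bi-Perron units. The assertion about units is known \cite{GL,GJLL}, but it comes out of the same argument.

\begin{proposition}\label{PropGalois}
Let $\phi$ be fully irreducible with geometric attracting tree $T$. Then $\lambda=\lambda(\phi)$ is an algebraic unit, and each Galois conjugate $\lambda'$ of $\lambda$ satisfies $\abs{\lambda'}\ge1/\lambda(\phi^\inv)$.
\end{proposition}

\begin{proof}
We claim that the translation lengths of $T$ lie in a finitely generated subgroup of $\R$, and that for each $\Q$-linear map $\theta\from\R\to\C$ there is a constant $C_\theta$ with
\begin{equation}\label{EqTheta}
\abs{\theta(\ell_T(w))}\le C_\theta\norm w\qquad\text{for all }w\in F_r.
\end{equation}

Take $K$ as in (T1). For each letter $z=x_i^{\pm1}$, choose a nonempty finite set $V_z\subset K\cap zK$ containing the frontier of $K\cap zK$ in $K$. Let $V\subset K$ be a finite set containing all the sets $V_z$ and $z^\inv V_z$, and all the endpoints and branch points of $K$. Let $L$ be the group generated by the distances between points of $V$.

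Any $q\in K$ lies on a segment between adjacent points of $V$. If $a$ is an endpoint of that segment, then $d(q,v)=d(a,v)\pm d(a,q)$ for every $v\in V$. Put $m(q)=\max_{v\in V}\abs{\theta(d(q,v))}$. It follows that there is a constant $C$, independent of $q$, with
\begin{equation}\label{EqOnePoint}
m(q)\le\abs{\theta(d(q,v))}+C\qquad\text{for every }v\in V.
\end{equation}
It also follows that if one of the distances $d(q,v)$ lies in $L$ then all of them do.

Fix $p\in V$. Let $w$ be a reduced word of length $n$ with prefixes $w_0,\ldots,w_n$. Let $q_i$ be the point of $w_iK$ nearest to $p$, and put $m_i=m(w_i^\inv q_i)$. Consider a step $w_{i+1}=w_iz$. The subtree $w_0K\cup\cdots\cup w_iK$ contains $p$ and meets $w_{i+1}K$, so it contains $q_{i+1}$. By (T1), $q_{i+1}\in w_i(K\cap zK)$. Hence $d(p,q_{i+1})=d(p,q_i)+d(q_i,q_{i+1})$, and there are two possibilities.
\begin{itemize}
\item If $q_{i+1}=q_i$, take $v\in V_z$. Then $d(w_{i+1}^\inv q_{i+1},z^\inv v)=d(w_i^\inv q_i,v)$, so $m_{i+1}\le m_i+C$ by \eqref{EqOnePoint}.
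\item If $q_{i+1}\ne q_i$, then $w_i^\inv q_{i+1}$ lies in the frontier of $K\cap zK$ in $K$, and hence in $V_z$. So $\abs{\theta(d(q_i,q_{i+1}))}\le m_i$, and $m_{i+1}\le C$ by \eqref{EqOnePoint}.
\end{itemize}
In both cases $\abs{\theta(d(p,q_i))}+m_i$ increases by at most $C$, and its initial value is at most $C$. Since $d(p,wp)=d(p,q_n)+d(w^\inv q_n,p)$, we get $\abs{\theta(d(p,wp))}\le C(n+1)$. The same induction shows that $d(p,q_i)$ and the distances from $w_i^\inv q_i$ to the points of $V$ lie in $L$, so $d(p,wp)\in L$. The claim follows, because a nonzero translation length is given by $\ell_T(w)=d(p,w^2p)-d(p,wp)$.

The group generated by the translation lengths is thus finitely generated. It is nonzero and is invariant under multiplication by $\lambda^{\pm1}$, so $\lambda$ is a unit. Scale $T$ so that $\ell_T(w)=1$ for some $w$, and let $\theta$ extend the field embedding of $\Q(\lambda)$ which takes $\lambda$ to $\lambda'$. By \eqref{EqTheta},
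$$\abs{\lambda'}^{-n}=\abs{\theta(\ell_T(\phi^{-n}(w)))}\le C_\theta\norm{\phi^{-n}(w)}.$$
Taking $n$th roots finishes the proof.
\end{proof}

Now let $\phi$ be parageometric, with $\lambda(\phi)$ of degree $D$. The product of the $D$ conjugates of $\lambda(\phi)$ has modulus $1$, so Proposition~\ref{PropGalois} gives $\lambda(\phi)\le\lambda(\phi^\inv)^{D-1}$. Together with \eqref{EqRank} and \cite[Theorem 1]{HM:para}, this proves Theorem~\ref{ThmPara}.

\section{Proof of Theorems \ref{ThmAll} and \ref{ThmLength}}\label{SectionSharp}

The inequalities in these theorems were proved in Section~\ref{SectionUpper}, and it remains to construct examples. Let $r\ge3$. The letter $C$ denotes positive constants which are independent of the parameters $j$ and $k$ below. The maps we use twist $k$ times around a loop whose conjugacy class stays short under $2r-2$ inverse iterates. Over that many iterates the twists multiply in the forward direction, but only add in the backward direction.

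\subsection{The forward maps}

Let $G$ be the graph with vertices $v_1,\ldots,v_r$, a loop $a_i$ at each $v_i$, and a \emph{bridge} $b_i$ from $v_i$ to $v_{i+1}$ for $i<r$. Collapsing the bridges identifies $\pi_1G$ with $F_r$, with $a_i$ corresponding to $x_i$. Define a loop $z$ at $v_r$, and paths $p,q$ from $v_r$ to $v_2$, by
$$z=\bar b_{r-1}a_{r-1}b_{r-1}a_r,\qquad p=\bar b_{r-1}a_{r-1}\cdots\bar b_2a_2,\qquad q=\bar b_{r-1}\bar a_{r-1}\cdots\bar b_2\bar a_2.$$
For $k\ge0$ and $j\ge1$ we define maps $g_k,h_j\from G\to G$. Both send $v_i\mapsto v_{i+1}$ and $a_i\mapsto a_{i+1}$ for $i<r$, send $b_i\mapsto b_{i+1}$ for $i<r-1$, and send $v_r\mapsto v_2$. On the two remaining edges,
\begin{align*}
g_k(b_{r-1})&=z^kq,&g_k(a_r)&=\bar b_1a_1b_1\,a_2,\\
h_j(b_{r-1})&=q,&h_j(a_r)&=\bar b_1a_1b_1\,(\bar p\,\bar a_r\,z^j\,a_r\,p)\,a_2.
\end{align*}

Call an edge path \emph{good} if it is reduced and has no two consecutive bridges. For loops considered up to free homotopy we impose this condition cyclically.

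\begin{fact}\label{FactGood}
The maps $g_k$ and $h_j$ take good loops to good loops. A good loop with $n$ bridge crossings represents a conjugacy class of length at least $n$.
\end{fact}

\begin{proof}
Divide the directions at $v_i$ into three classes: $\{a_i\}$, $\{\bar a_i\}$, and the bridge directions. A path is good exactly when each of its turns joins two different classes. The image of every edge is good, by inspection. For $i<r$, both maps take the three classes at $v_i$ into the corresponding classes at $v_{i+1}$. They take the directions $a_r,\bar a_r,\bar b_{r-1}$ at $v_r$ to $\bar b_1,\bar a_2,a_2$. So distinct classes go to distinct classes, which proves the first statement. The second holds because each bridge in a good loop is followed by one of the edges $a_i,\bar a_i$.
\end{proof}

\subsection{Their inverses}

Put
$$y=x_{r-2}x_{r-1},\qquad s=x_{r-2}^\inv\cdots x_1^\inv,\qquad u=x_{r-1}\cdots x_1.$$
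Let $\Psi_k,\Theta_j$ be the endomorphisms of $F_r$ induced by $g_k,h_j$, using the base point $v_1$. Both take $x_i$ to $x_{i+1}$ for $i<r$. So both take $y,s,u$ to the words read along $z,q,a_rp$. Solving the formula for the image of $x_r$ for $x_1$, we find that they are surjective, and hence are automorphisms. Their inverses take $x_{i+1}$ to $x_i$ for $i<r$, and
\begin{equation}\label{EqInverses}
\Psi_k^\inv(x_1)=s^\inv y^{-k}x_r\,y^ks\,x_1^\inv,\qquad\Theta_j^\inv(x_1)=s^\inv x_r\,s\,x_1^\inv u^\inv y^{-j}u.
\end{equation}

\begin{fact}\label{FactShort}
For $j,k\ge1$ we have $\abs{\Psi_k^{-(2r-2)}}\le Ck$ and $\abs{\Psi_k^{-(2r-3)}\Theta_j^\inv}\le C(j+k)$.
\end{fact}

\begin{proof}
For $n=0,\ldots,2r-3$, the conjugacy classes of $\Psi_k^{-n}(y)$ are those of
$$x_{r-2}x_{r-1},\ \ldots,\ x_1x_2,\ x_r,\ x_{r-1},\ \ldots,\ x_1.$$
So for these $n$ the automorphism $\Xi=\Psi_k^{-n}$ satisfies $\norm{\Xi(y)}\le2$, and therefore $\abs{\Xi(y^i)}\le\abs{\Xi(y)}+2\abs i$ for all $i\in\Z$. By \eqref{EqInverses},
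$$\abs{\Xi\Psi_k^\inv}\le C(\abs\Xi+k)\qquad\text{and}\qquad\abs{\Xi\Theta_j^\inv}\le C(\abs\Xi+j).$$
The fact follows by induction on $n$.
\end{proof}

\subsection{Sharpness in Theorem \ref{ThmLength}}

Let $\Phi=\Psi_k^{-(2r-2)}$, with outer class $\phi$, so that $\abs\phi\le\abs\Phi\le Ck$. The path $g_k(b_{r-1})$ crosses $b_{r-1}$ at least $k$ times. The good loop $z$ represents $w=x_{r-1}x_r$, so Fact~\ref{FactGood} gives $\norm{\phi^\inv(w)}\ge k^{2r-2}$. By Fact~\ref{FactSize}, $\abs{\phi^\inv}\ge k^{2r-2}/(2r)$.

Next define $\Phi'(x)=w^k\Phi(x)w^{-k}$, so that $\abs{\Phi'}\le Ck$. The loop $\bar z^ka_rz^k\,\bar b_{r-1}a_{r-1}b_{r-1}$ is good and crosses $b_{r-1}$ at least $k$ times. Hence
$$\abs{(\Phi')^\inv(x_r)}+\abs{\Phi^\inv(x_{r-1})}\ge\norm{\Phi^\inv(w^{-k}x_rw^kx_{r-1})}\ge k^{2r-1}.$$
So one of $\abs{\Phi^\inv}$, $\abs{(\Phi')^\inv}$ is at least $k^{2r-1}/(2r)$. Since $k\ge1$ is arbitrary, Theorem~\ref{ThmLength} follows.

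\subsection{Density in Theorem \ref{ThmAll}}

Let $\psi_{j,k}$ be the outer class of $\Theta_j\Psi_k^{2r-3}\Psi_0^n$, where $1\le k\le j$ and the integer $n\ge0$ will be fixed in a moment. The path $g_0(b_{r-1})$ crosses $b_{r-1}$. The path $g_k(b_{r-1})$ crosses each of $b_{r-1}$ and $a_r$ at least $k$ times, and $h_j(a_r)$ crosses $b_{r-1}$ at least $j$ times. So $h_jg_k^{2r-3}g_0^n$ multiplies the number of crossings of $b_{r-1}$ by at least $jk^{2r-3}$. Iterate on the good loop $z$ for the lower bound, and multiply the lengths of the factors for the upper bound, to get
\begin{equation}\label{EqForward}
jk^{2r-3}\le\lambda(\psi_{j,k})\le Cjk^{2r-3}.
\end{equation}

On homology each $\Psi_k$ acts by the matrix $A$ with $Ax_i=x_{i+1}$ for $i<r$ and $Ax_r=x_1+x_2$. This matrix is primitive, because its transition graph is strongly connected and has cycles of lengths $r$ and $r-1$. Its characteristic polynomial $\xi^r-\xi-1$ is irreducible \cite{Selmer}. The automorphism $\Theta_j$ acts by $(I+jE)A$, where $Ex_1=x_{r-1}+x_r$ and $Ex_i=0$ for $i>1$. Note that $E^2=0$. With $N=n+2r-2$, the homology matrix of $\psi_{j,k}$ is $M_j=(I+jE)A^N$, and
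$$\tr M_j^\inv=\tr A^{-N}-j\tr(A^{-N}E).$$
Here $\tr(A^{-N}E)$ is the first coordinate of $A^{-N}(x_{r-1}+x_r)$. By irreducibility, these vectors span $\Q^r$ as $N$ runs through any $r$ consecutive values. We may therefore fix $n$ so that $\tr(A^{-N}E)\ne0$. By \eqref{EqTrace} and Facts~\ref{FactSize} and~\ref{FactShort}, for all large $j$ we have
\begin{equation}\label{EqBackward}
j/C\le\lambda(\psi_{j,k}^\inv)\le Cj.
\end{equation}

The characteristic polynomial of $M_j$, regarded as an element of $\Q[j,\xi]$, is monic in $\xi$. Its specialization at $j=0$ is irreducible by Fact~\ref{FactHomology}(1), so it is irreducible in $\Q[j,\xi]$. By Hilbert's irreducibility theorem its specialization is irreducible for infinitely many positive integers $j$. The matrix $M_j\ge A^N$ is primitive, so by the Perron--Frobenius theorem and Fact~\ref{FactHomology}(1), $\psi_{j,k}$ is fully irreducible for these $j$ and all $k$.

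Given $\epsilon\in[0,1]$, let $j\to\infty$ through these values and put $k=\lceil j^\epsilon\rceil$. By \eqref{EqForward} and \eqref{EqBackward},
$$\delta(\psi_{j,k})\to1+(2r-3)\epsilon.$$
These limits fill $[1,2r-2]$. Since $\delta(\phi^\inv)=1/\delta(\phi)$, this and \eqref{EqRank} prove Theorem~\ref{ThmAll}.

\section{Proof of Theorem \ref{ThmParaSharp}}\label{SectionParaExamples}

\subsection{Density of the parageometric ratios}

Let $r\ge3$, and let $(k_i)_{i\in\Z}$ be a sequence of integers $k_i\ge3$ with period $r-1$. Define $c_i\in F_r$ for all $i\in\Z$ by
$$c_i=x_i\quad(1\le i\le r),\qquad c_{i+r}=c_{i+r-1}^{k_i}\,c_i.$$
With all the $k_i$ equal to $1$, this recursion describes the introductory example of \cite{HM:para} and its higher rank analogues, which are studied in \cite{Jullian}.

Any $r$ consecutive terms form a basis, in which all later terms are positive words. Define a positive automorphism by $\Phi(x_i)=c_{i+r-1}$, and let $\phi$ be its outer class. By periodicity $\Phi(c_i)=c_{i+r-1}$ for all $i$. In particular
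$$\Phi^\inv(x_i)=x_i^{-k_i}x_{i+1}\quad(i<r),\qquad\Phi^\inv(x_r)=x_1.$$
The characteristic polynomial of $M_\phi^\inv$ is $\xi\prod_{i=1}^{r-1}(\xi+k_i)-1$. By Rouch\'e's theorem it has exactly one root in the closed unit disc. So $\phi$ is Pisot. By Fact~\ref{FactHomology}, $\phi$ is fully irreducible and not geometric, and $\lambda=\lambda(\phi)=\rho(M_\phi)$ has degree $r$.

The root in the disc is $1/\lambda$, so $\lambda=\prod(k_i+1/\lambda)$. Also $\tr M_\phi^\inv=-\sum k_i$. Using \eqref{EqTrace} and the formula for $\Phi^\inv$, we obtain
$$\prod_{i=1}^{r-1}k_i\le\lambda(\phi)\le\prod_{i=1}^{r-1}(k_i+1),\qquad\frac1r\max k_i\le\lambda(\phi^\inv)\le1+\max k_i.$$
Take $k_1=j$ and $k_2=\cdots=k_{r-1}=\lceil j^\epsilon\rceil+2$, where $\epsilon\in[0,1]$. Then $\delta(\phi)\to1+(r-2)\epsilon$ as $j\to\infty$. Part (1) of Theorem~\ref{ThmParaSharp} now follows from Theorem~\ref{ThmPara} and the next lemma.

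\begin{lemma}
The attracting tree $T$ of $\phi$ is geometric.
\end{lemma}

\begin{proof}
Let $t$ and $o$ be as in Section~\ref{SectionTrees}. By \eqref{EqPositive}, $d_T(o,wo)=t(w)$ for every positive word $w$ in the $c_i$. The numbers $t(c_i)$ are positive, and they tend to $0$ as $i\to-\infty$.

Suppose that $T$ is not geometric, and consider a tree $S$ as in (T2). In either tree, define the \emph{overlap} of a pair $(\alpha,\beta)$ of group elements to be the length of $[o,\alpha o]\cap[o,\beta o]$. Let $\mathcal A(n)$ be the following assertion.
\begin{itemize}
\item[(a)] $d_S(o,c_io)=t(c_i)$ for $n-r<i\le n$.
\item[(b)] The pair $(c_{n-r+1}c_n,\;c_n)$, and the pairs $(c_ic_n,\;c_n^2)$ for $n-r+2\le i\le n-1$, have the same overlaps in $S$ as in $T$.
\end{itemize}
This involves finitely many distances, so we can choose $S$ to satisfy $\mathcal A(r)$. Since $S\to T$ is $1$-Lipschitz, (a) implies that every positive word in $c_{n-r+1},\ldots,c_n$ traces a geodesic in $S$, as it does in $T$.

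We show that $\mathcal A(n)$ implies $\mathcal A(n-1)$. Write $a=c_{n-1}$, $c=c_{n-r}$ and $k=k_{n-r}$, so that $c_n=a^kc$. The pair with $i=n-1$ is
\begin{equation}\label{EqPair}
(ac_n,\;c_n^2)=(a^k\cdot ac,\;a^k\cdot ca^kc).
\end{equation}
Its overlap is at least $kt(a)$ in $T$, and hence in $S$. Let $\gamma$ parameterize $[o,c_no]\subset S$ by arc length. Since $[o,ac_no]=[o,ao]\cup a[o,c_no]$, we have
$$\gamma(t(a)+s)=a\gamma(s)\qquad\text{for }0\le s\le(k-1)t(a).$$
It follows that $\gamma(kt(a))=a^ko$. Therefore $d_S(o,co)=t(c_n)-kt(a)=t(c)$, which proves (a) for $n-1$.

The pairs in (b) for $n-1$ are $(ca,a)$, and $(c_ia,a^2)$ for $n-r+1\le i\le n-2$. Up to order, the first is obtained from \eqref{EqPair} by deleting the common prefix $a^k$ and then truncating both words. Each of the others is a truncation of the pair for $n$ with the same index $i$, because $k\ge2$. All the words involved trace geodesics in both trees. Thus in both trees, deleting a common prefix subtracts its $t$-value from the overlap, and truncating replaces the overlap by its minimum with the $t$-values of the two shorter words. This proves (b) for $n-1$.

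By induction $d_S(o,c_io)=t(c_i)$ for all $i\le r$. These numbers are positive and tend to zero, which contradicts properness of the action on $S$.
\end{proof}

\subsection{Nearly symmetric examples}

For part (2) we use the substitutions of Arnoux and Rauzy \cite{AR}. Let $\tau_i$ and $\tau_i'$ fix $x_i$, and for $j\ne i$ let $\tau_i(x_j)=x_ix_j$ and $\tau_i'(x_j)=x_jx_i$. These differ by an inner automorphism. So for $k\ge1$ the positive automorphisms
$$\Phi=\tau_1^k\cdots\tau_r^k\qquad\text{and}\qquad\Phi'=(\tau_1')^k\cdots(\tau_r')^k$$
represent the same outer class $\phi_k$. On homology $\tau_i$ acts by $I+N_i$, where $N_ix_i=0$ and $N_ix_j=x_i$ for $j\ne i$. Avila and Delecroix \cite[Theorem 1]{AD}, working with the transposes, prove that every product of the matrices $I+N_i$ in which each of them occurs is Pisot. By Fact~\ref{FactHomology}, $\phi_k$ is fully irreducible and not geometric.

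Let $T$ be its attracting tree, and let $o,o'\in T$ be the base points of $\Phi,\Phi'$. Each $\Phi(x_j)$ ends with $x_j$. So the segments from $o$ to $x_1^\inv o,\ldots,x_r^\inv o$ and $x_1o$ leave $o$ in $r+1$ distinct directions. Each $\Phi'(x_j)$ begins with $x_j$, so the same is true of the segments from $o'$ to $x_1o',\ldots,x_ro'$ and $x_1^\inv o'$.

Extend $t$ linearly over the edges of the Cayley tree. The extension is $1$-Lipschitz, and precomposing it with the lift of the train track map given by $\Phi$ multiplies it by $\lambda(\phi_k)$. It therefore descends to a $1$-Lipschitz function $h\from T\to\R$ with $h(wp)=h(p)+t(w)$. By \eqref{EqPositive}, $h$ decreases at unit speed along the $r$ segments $[o,x_j^\inv o]$, and increases at unit speed along the $r$ segments $[o',x_jo']$. If $o$ and $o'$ lie in the same orbit, it follows that they have valence at least $2r$. Otherwise they give two orbits of valence at least $r+1$. In both cases (T3) shows that $T$ is geometric, so $\phi_k$ is parageometric.

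Finally, $N_i^2=0$, so as $k\to\infty$,
$$k^{-r}M_{\phi_k}\to N_1\cdots N_r\qquad\text{and}\qquad(-k)^{-r}M_{\phi_k}^\inv\to N_r\cdots N_1.$$
The two limits have rank one, and they fix $x_1$ and $x_r$ respectively. Both therefore have spectral radius $1$. By \cite[Theorem 1]{HM:para} and \eqref{EqTrace},
$$1<\frac{\lambda(\phi_k)}{\lambda(\phi_k^\inv)}\le\frac{\rho(M_{\phi_k})}{\rho(M_{\phi_k}^\inv)}\longrightarrow1,$$
which proves part (2) of Theorem~\ref{ThmParaSharp}.

\end{document}
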